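# Finitely many physical measures for an open and dense set of $C^2$ partially hyperbolic surface endomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tsujii proved that, for $r\ge19$, a residual set of $C^r$ partially hyperbolic surface endomorphisms have finitely many physical measures whose basins cover almost every point. We prove this for an open and dense set and for every $r\ge2$. Critical points are allowed.

## 1. Introduction

Let $M$ be the torus $\mathbb R^2/\mathbb Z^2$, or a compact region in it with $C^2$ boundary, and let $m$ be Lebesgue measure. As in [T], a map $f:M\to M$ is *partially hyperbolic* if there are continuous line fields with $TM=E^c\oplus E^u$ and constants $C,\lambda>0$ such that
$$\|Df^n|E^u\|\ge C^{-1}e^{\lambda n},\qquad \|Df^n|E^c\|\le Ce^{-\lambda n}\|Df^n|E^u\|\qquad(n\ge0).$$
The field $E^c$ is then forward invariant, while $E^u$ need not be. Let $\mathcal{PH}^r$ be the space of such maps of class $C^r$.

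The *basin* $B(\mu)$ of an invariant probability $\mu$ is the set of points whose empirical measures converge to $\mu$. The measure is *physical* if $m(B(\mu))>0$.

**Previous results.** Tsujii [T] proved that a residual set of maps in $\mathcal{PH}^r$, $r\ge19$, have finitely many ergodic physical measures whose basins have full measure. Among maps without critical points he obtained a residual set for $r\ge2$. To my knowledge these remain the best results for the whole class; see the accounts in [CV, ACS].

Open sets are known under additional hypotheses, such as a mostly contracting centre [BV, An], or for special classes of smooth local diffeomorphisms [CL, TZ1]. Cantarino and Santiago [CS] proved absolute continuity of fully supported ergodic $u$-Gibbs measures with positive centre exponent, for strongly transitive, non-special local diffeomorphisms. A related open result, near time-one maps of Anosov flows, is in [TZ2].

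**Theorem.** *There is a $C^2$-open set $\mathcal O\subset\mathcal{PH}^2$ such that $\mathcal O\cap\mathcal{PH}^r$ is dense in $\mathcal{PH}^r$ for every $r\in\{2,3,\dots,\infty\}$, and every $g\in\mathcal O$ has the following properties.*

1. *It has finitely many physical measures. They are ergodic, and their basins cover $m$-almost all of $M$.*
2. *They are exactly the ergodic $u$-Gibbs measures. Each has finite centre exponent, and is absolutely continuous if that exponent is nonnegative.*
3. *If $g_i\to g$ in $C^2$, every limit of physical measures of $g_i$ is a convex combination of those of $g$.*

Part 1 improves [T, Theorem 1.1] in two ways: $r\ge19$ becomes $r\ge2$, and "residual" becomes "open and dense". The second improvement is new even for $C^\infty$ maps without critical points. We do not prove that the physical measures are hyperbolic. Nor do we extend Tsujii's further results on shyness, or on absolute continuity when the centre exponent is negative.

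**Method.** We use the entropy $F_2(\mu)$ of the previous point of an orbit, given the present 2-jet of its unstable curve. The condition is that $F_2(\mu)$ be smaller than the unstable exponent for every $u$-Gibbs measure. Together with a mild condition on the critical set, it controls recurrence to that set (§6), and it gives the theorem on a $C^2$-neighbourhood (§7). It holds on a dense set (§8).

From [T] we use the preliminaries and one result on $C^{19}$ maps, stated in §8.

## 2. Preliminaries

Write $J_g=\det Dg$, $\mathcal C_g=\{J_g=0\}$ and $\Delta_g=\log^+(1/|J_g|)$. The letters $C$ and $c$ denote large and small positive constants, and $\asymp$ means equality up to such factors. The normalized restriction of a measure $\nu$ to a set $A$ is $\nu_A$.

The maps that send $M$ into its interior, and for which $0$ is a regular value of $J$, are open and dense in $\mathcal{PH}^r$ [T, Lemma 3.1]. Fix a small $C^2$-neighbourhood $\mathcal U$ of one of them. All maps below lie in $\mathcal U$. Facts (P1)–(P5) are standard and uniform on $\mathcal U$; see [T, §§3.2–3.5].

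**(P1)** There is a continuous field of closed cones transverse to $E^c$. Let $Y$ be the set of pairs $(x,E)$ with $E$ a line in the cone at $x$. There is a compact set $Y'\subset\operatorname{int}Y$, lying over $\operatorname{int}M$, with $gY\subset\operatorname{int}Y'$. The cocycles $a_n=\|Dg^n|E\|$ and $b_n=|J_{g^n}|/a_n$ on $Y$ satisfy
$$\|Dg^n\|\asymp a_n\ge ce^{\lambda n},\qquad \|(Dg^n)^{-1}\|^{-1}\asymp\|Dg^n|E^c\|\asymp b_n\le Ce^{-\lambda n}a_n .$$

**(P2)** If $\sum_{k<n}d(g^kx,g^ky)\le C$, then $a_n(x)\asymp a_n(y)$.

**(P3)** If $y,y'$ are within $c|J_g(x)|$ of a regular point $x$, then $d(y,y')\le C\,d(gy,gy')/|J_g(x)|$.

### Jets

A 0-jet is a point, and a 1-jet is an element of $Y$. A 2-jet is a 1-jet together with a curvature vector normal to $E$. If $E$ is spanned by the unit vector $v$ of angle $\vartheta$, and $\kappa$ is the signed curvature, the action of $g$ satisfies
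$$\frac{\partial\vartheta'}{\partial\vartheta}=\pm\frac{b_1}{a_1},\qquad \kappa'=\pm\frac{b_1}{a_1^2}\,\kappa+\frac{\det(Dg\,v,D^2g(v,v))}{a_1^3}.\tag{1}$$
Thus curvatures stay bounded, and two jets of bounded curvature over one orbit approach each other at rate $Ce^{-\lambda n}$.

Consequently a *history* $\hat x=(x_0,x_{-1},\dots)$, with $gx_{-k-1}=x_{-k}$, determines unstable jets
$$j_0=x_0,\qquad j_1=(x_0,E(\hat x)),\qquad j_2=(x_0,E(\hat x),\kappa(\hat x)).$$
Let $\hat\mu$ be the natural extension of an invariant probability $\mu$. The law of $j_l$ under $\hat\mu$ is the only compactly supported invariant measure on $l$-jets that projects to $\mu$. The exponents are
$$\chi_u(\mu)=\int\log a_1(j_1)\,d\hat\mu,\qquad \chi_c(\mu)=\int\log b_1(j_1)\,d\hat\mu=\int\log\|Dg|E^c\|\,d\mu.$$
They satisfy $\chi_u\ge\lambda$, $\chi_u-\chi_c\ge\lambda$ and $\chi_u+\chi_c=\int\log|J_g|\,d\mu$.

### Standard pairs

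A *standard curve* is a $C^{1,1}$ curve with 1-jets in $Y'$, curvature at most $K_0$, and length in $[\delta_0,2\delta_0]$. A *standard pair* is such a curve with a probability whose logarithmic density is $K_1$-Lipschitz. Standard pairs form a compact space.

A *standard family* is a probability on $M$ that is an average of standard pairs. Such an average lifts to jets by taking the jets of the curves. For suitable $K_0,K_1,n_0$ and small $\delta_0$ we have:

**(P4)** For $n\ge n_0$, a standard pair can be cut into *$n$-arcs*, each of which, with its conditional measure, is mapped by $g^n$ to a standard pair. The $n$-arc through $x$ has length $\asymp1/a_n(x)$.

**(P5)** If $x,y$ lie on a standard curve $\gamma$ and $d(g^kx,g^ky)\le\delta_0$ for $0\le k<n$, then the arc of $g^n\gamma$ between their images has length at most $2d(g^nx,g^ny)$.

These also hold for small translates of standard curves. Every point of $g(M)$ is interior to a parallelogram made of parallel standard segments. We also need:

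**(P6)** Given $f$ and $\theta>0$, there are $s>0$ and $k_0$ with this property. For $g$ near $f$, $k\ge k_0$ and standard $\gamma$, the curvature vector of $g^k\gamma$ oscillates by less than $\theta$ on arcs of length $s$.

Indeed, up to an error $Ce^{-\lambda k_0}$, this curvature is a continuous function of $g$ and of the 1-jet $k_0$ steps earlier.

The set $\mathcal G(g)$ of *$u$-Gibbs measures* consists of the invariant standard families. It is nonempty, compact and convex. If $g_i\to g$, limits of elements of $\mathcal G(g_i)$ belong to $\mathcal G(g)$.

**Lemma 1.**

(a) *If a probability $\nu$ is absolutely continuous with respect to a standard family, the total variation distance from $g^n_*\nu$ to the set of standard families tends to $0$. The same holds for the lifts to 1-jets.*

(b) *Almost every ergodic component of a measure in $\mathcal G(g)$ is in $\mathcal G(g)$.*

(c) *Let $g_i\to f$ and $T_i\to\infty$. Let $\sigma_i$ be standard pairs with $\log\sigma_i(A_i)=o(T_i)$. Then every limit of $T_i^{-1}\sum_{k<T_i}(g_i^k)_*(\sigma_i)_{A_i}$ is in $\mathcal G(f)$.*

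*Proof.* (a) On each curve, replace the density by its averages over the $n$-arcs. The error tends to zero in $L^1$.

(b) By (a), $\mu_A\in\mathcal G(g)$ for every invariant set $A$ of positive measure. Almost every component is a weak limit of such measures.

(c) We use the large deviation method of [D]. Let $\varphi$ be Lipschitz, $\alpha=\max_{\mathcal G(f)}\int\varphi$, and $\varphi_p=p^{-1}\sum_{k<p}\varphi\circ g^k$. Fix $\varepsilon>0$. By compactness, for a large $p$ and all $g$ near $f$, every standard pair has $\int\varphi_p\,d\sigma\le\alpha+\varepsilon$.

Let $\mathcal F_k$ be the partition obtained by cutting into $p$-arcs $k$ times in succession. Then $\mathbb E[\varphi_p\circ g^{kp}\mid\mathcal F_k]\le\alpha+\varepsilon$. Also $\varphi_p\circ g^{kp}$ oscillates by at most $C/p\le\varepsilon$ on the atoms of $\mathcal F_{k+1}$. Azuma's inequality gives $\sigma\{\varphi_T>\alpha+4\varepsilon\}\le e^{-cT}$ for large $T$, uniformly in $g$ and $\sigma$.

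So any limit $\mu$ has $\int\varphi\,d\mu\le\alpha$. The Hahn–Banach theorem gives $\mu\in\mathcal G(f)$. ∎

## 3. Folding entropy of jets

For an invariant probability with $\mu(\mathcal C_g)=0$, define
$$F_l(\mu)=H_{\hat\mu}(x_{-1}\mid j_l),\qquad l=0,1,2.$$
The conditional laws are atomic, since a point has only countably many regular preimages. The quantity $F_0$ is Ruelle's folding entropy [R2], and $F_2\le F_1\le F_0$.

The pair $(j_l,x_{-k})$ and the $l$-jet at time $-k$ determine each other. Hence the conditional probability $\hat\mu(x_{-n}\mid j_l)$ is a multiplicative cocycle, and
$$H(x_{-n}\mid j_l)=nF_l,\qquad -\tfrac1n\log\hat\mu(x_{-n}\mid j_l)\to F_l\ \text{ a.e. if $\mu$ is ergodic.}\tag{2}$$
The ergodic component is a function of $x_0$, so $F_l(\mu)$ is the average of $F_l$ over the components.

**Definition.** A map $f\in\mathcal U$ is *good* if:

- **(H1)** every $f$-invariant probability gives zero mass to $\mathcal C_f$;
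- **(H2)** $F_2(\mu)<\chi_u(\mu)$ for every $\mu\in\mathcal G(f)$.

Define a label $\xi_L(x)$ as follows. It is trivial if $\Delta(x)\le L$. Otherwise it records $n=\lceil\Delta(x)\rceil$ and the square containing $x$ in a grid of mesh $ce^{-n}$. Give weight $1$ to the trivial label and $e^{-3n}$ to the others. Gibbs' inequality yields, for any random point $x$,
$$H(\xi_L(x))\le3\,\mathbb E\big[(\Delta+1)1_{\Delta>L}\big]+Ce^{-L}.\tag{3}$$
By (P3), $g$ is injective on the atoms of $\xi_L\vee\mathcal P$ when $\mathcal P$ is a finite partition of diameter less than $ce^{-L}$. In particular, if $\Delta\in L^1(\mu)$, there is a countable partition $\mathcal A$ of finite entropy with $\operatorname{diam}\mathcal A(x)\le c|J_g(x)|$.

The next lemma is a semicontinuity statement; compare [LW] for $F_0$.

**Lemma 2.** *Let $g_i\to f$, and let $\zeta_i$ be random $l$-jets in a fixed compact set, with base points $x_i$. Suppose that the laws of $\zeta_i$ and $g_i\zeta_i$ have the same limit, whose projection $\mu$ satisfies $\mu(\mathcal C_f)=0$. Let $\eta_i$ be random variables such that the distance from $g_i\zeta_i$ to some function of $\eta_i$ tends to $0$ in probability.*

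(a) *For every finite partition $\mathcal P$ with $\mu$-null boundaries,*
$$\limsup H\big(\mathcal P(x_i),\operatorname{sign}J_{g_i}(x_i)\mid\eta_i\big)\le F_l(\mu).$$

(b) *If $\eta_i$ determines $g_ix_i$ and the variables $\Delta_{g_i}(x_i)$ are uniformly integrable, then $\limsup H(x_i\mid\eta_i)\le F_l(\mu)$.*

*Proof.* The limit is invariant, so it is the law of $j_l$ under $\hat\mu$. Let $\pi$ denote the label in (a). Choose a finite partition $\mathcal Q$ of jet space, with null boundaries, such that $H(\pi(x_{-1})\mid\mathcal Q(j_l))\le F_l(\mu)+\varepsilon$.

The joint law of $\pi(x_i)$ and $\mathcal Q(g_i\zeta_i)$ converges to that of $\pi(x_{-1})$ and $\mathcal Q(j_l)$. By Fano's inequality, $H(\mathcal Q(g_i\zeta_i)\mid\eta_i)\to0$. This proves (a).

For (b), take $\mathcal P$ of diameter less than $ce^{-L}$. Then $x_i$ is determined by $\eta_i$, $\mathcal P(x_i)$ and $\xi_L(x_i)$. Use (a) and (3), and let $L\to\infty$. ∎

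## 4. Nonnegative centre exponent

A planar measure that decomposes along curves in two independent directions is absolutely continuous. This principle goes back to Alberti [Al]; see also [DR]. We need a quantitative form, based on the estimate for transverse curves that also underlies [T, §6].

**Lemma 3.** *For each $\beta>0$ there are $c_\beta,C_\beta>0$ with the following property. Let $(x,E)$ be a random 1-jet whose law is within $c_\beta$, in total variation, of a lifted standard family. Let $E'$ be a conditionally independent copy of $E$ given $x$. If $\mathbb E\,\angle(E,E')\ge\beta$, then the law of $x$ dominates a measure $\rho m$ with $\int\rho\,dm\ge c_\beta$ and $\|\rho\|_2\le C_\beta$.*

*Proof.* Divide the projective line into arcs of length at most $\beta/8$. For suitable $c_\beta$, two of these arcs $I,I'$ are at distance at least $\beta/4$ and satisfy $\mathbb P(E\in I,E'\in I')\ge3c_\beta$. Hence the measures $\mathbb P(x\in\cdot\,,E\in I)$ and $\mathbb P(x\in\cdot\,,E\in I')$ have a common part of mass at least $3c_\beta$.

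Let $\nu_I,\nu_{I'}$ be the corresponding measures for the standard family. Then $\nu'=\operatorname{law}(x)\wedge\nu_I\wedge\nu_{I'}$ has mass at least $c_\beta$.

For two standard curves, the map $(s,t)\mapsto\gamma_1(s)-\gamma_2(t)$ is uniformly bi-Lipschitz on a square of fixed size around any point where the tangents lie in $I$ and $I'$. Therefore
$$(\nu'\times\nu')\{d(x,y)<r\}\le(\nu_I\times\nu_{I'})\{d(x,y)<r\}\le C(\beta)r^2.$$
So the functions $\nu'(B(\cdot,r))/\pi r^2$ are bounded in $L^2$. A weak limit as $r\to0$ is the density of $\nu'$. ∎

**Lemma 4.** *Let $G$ be a map with bounded $C^2$ norm on an open subset of a flat manifold. Let $z_0,\dots,z_{-n}$ be a backward orbit at a definite distance from the boundary. Suppose that $\beta\ge0$ and*
$$\|(DG^{k-j}(z_{-k}))^{-1}\|\le Re^{\beta(k-j)}\qquad(0\le j\le k\le n).$$
*If $R/n$ is large enough, depending only on $\beta$, the $C^2$ bound and that distance, then the inverse branches $\Phi_k$ of $G^k$ along the orbit are defined on $B(z_0,R^{-6}e^{-\beta n})$. They satisfy $\|D\Phi_k\|\le2Re^{\beta k}$.*

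*Proof.* We use induction on $k$. The image of $\Phi_{k-1}$ is within $2R^{-5}$ of $z_{-k+1}$. The local inverse of $G$ there is defined on a ball of radius $cR^{-2}$ and has second derivative at most $CR^3$. So $\Phi_k$ is defined.

Moreover $D\Phi_k=(P_k+P_k')D\Phi_{k-1}$, where $P_k=DG(z_{-k})^{-1}$ and $\|P_k'\|\le CR^{-2}$. Thus
$$D\Phi_k=P_k\cdots P_1+\sum_{j\le k}P_k\cdots P_{j+1}P_j'\,D\Phi_{j-1},$$
whose norm is at most $Re^{\beta k}(1+Cn/R)$. ∎

**Proposition 5.** *Let $\mu\in\mathcal G(g)$ be ergodic, with $\chi_c\ge0$ and $F_2<\chi_u$. Then $\mu\ll m$ and $F_1<\chi_u+\chi_c$.*

*Proof.* Since $\chi_c\ge0$, the function $\Delta$ is integrable. Let $\mathcal A$ be the partition from §3 and let $h$ be the entropy of $\mu$.

*Step 1: $\chi_u\le h=F_0\le\chi_u+\chi_c$.* The upper bound on $h$ is Ruelle's inequality [R1].

For the lower bound, take a finite partition of diameter less than $\delta_0$. By (P5), the points of an $n$-cylinder at which $a_n\ge e^{(\chi_u-\varepsilon)n}$ have mass at most $Ce^{-(\chi_u-\varepsilon)n}$ for every standard pair, hence for $\mu$. So $h\ge\chi_u$.

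Next, $F_0=H(\mathcal A(x_{-1})\mid x_0)\le h$. The reverse inequality is a case of Liu's folding inequality [Li]; here is a proof. Let $\mathcal A_p$ be the analogue of $\mathcal A$ for $g^p$, and let $\mathcal Q_s$ be the dyadic partitions. Then
$$h(g^p,\mathcal Q_s)\le H(\mathcal Q_s\mid g^{-p}\mathcal Q_s)\le H(\mathcal A_p\mid g^{-p}\mathcal Q_s)+C+2\int\log^+\|(Dg^p)^{-1}\|\,d\mu,$$
with $C$ absolute. The last two terms count the squares that meet the preimage of a square inside an atom of $\mathcal A_p$. As $s\to\infty$, the left side tends to $ph$ and the first term on the right tends to $pF_0$. The integral is $o(p)$, because $\chi_c\ge0$. So $h\le F_0$.

*Step 2: $E(\hat x)$ is not almost everywhere a function of $x_0$.* Suppose it is. Since $F_2<F_0$, the curvature is then not a function of $x_0$. Let $\hat x,\hat y$ be conditionally independent histories given $x_0=y_0$. For some $\theta>0$, the event
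$$E(\hat x)=E(\hat y),\qquad|\kappa(\hat x)-\kappa(\hat y)|>\theta\tag{4}$$
has positive probability. We show that its probability is zero.

Write $\mu=g^n_*\mu$, cut into $n$-arcs, and pass to a limit. By (P6), this represents $\mu$ as a standard family of $C^2$ curves with equicontinuous curvatures. Its lift to 2-jets is the law of $j_2$.

Fix $0<\varepsilon<\lambda/8$ and put $R=e^{\varepsilon n}$. The *word* of $\hat y$ is $(\mathcal A(y_{-1}),\dots,\mathcal A(y_{-n}))$. By the Shannon–McMillan and Birkhoff theorems, (2) and Step 1, there are compact sets $\Gamma_n$ with $\hat\mu(\Gamma_n)\to1$ on which:

- at most $e^{(h+\varepsilon)n}$ words occur;
- the word of $\hat y$ has conditional probability at most $e^{-(h-\varepsilon)n}$ given $y_0$;
- the hypothesis of Lemma 4 holds for $g$, with $\beta=0$.

Fix a word $w$ and a curve $\gamma$ of the family. Let $Z_w$ be the set of $x\in\gamma$ for which some $\hat y\in\Gamma_n$ with word $w$ has $y_0=x$, $E(\hat y)=T_x\gamma$ and $|\kappa(\hat y)-\kappa_\gamma(x)|>\theta$.

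Take such $x$ and $\hat y$, with their inverse branches $\Phi_k$. Push forward by $g^n$ the constant line field given by the unstable direction at $y_{-n}$. This gives a $C^1$ line field $S$ on $B(x,R^{-6})$, with derivative at most $C\sum_ke^{-\lambda k}\|D\Phi_k\|\le CR$. By (1) and the uniform continuity of $D^2g$, its integral curves have curvature $\kappa(\hat y)+o(1)$, uniformly as $n\to\infty$.

Let $\phi$ be the signed angle from $S$ to the tangent of $\gamma$. It vanishes at $x$, so $|\phi|\le CR^{-5}$ on the arc of radius $R^{-6}$ about $x$. On that arc,
$$\phi'=\kappa_\gamma(x)-\kappa(\hat y)+o(1)+O(R|\phi|),$$
so $|\phi'|\ge\theta/2$ for large $n$.

By (P3), any history with word $w$ that ends on this arc follows the branches $\Phi_k$. Its unstable direction is therefore within $Ce^{-\lambda n}$ of $S$. So $Z_w$ meets the arc in length at most $Ce^{-\lambda n}$, and $Z_w$ has total length at most $CR^6e^{-\lambda n}$.

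Sum over the words and integrate over the curves. The probability that (4) holds and $\hat y\in\Gamma_n$ is at most
$$e^{(h+\varepsilon)n}\,e^{-(h-\varepsilon)n}\,CR^6e^{-\lambda n}=Ce^{(8\varepsilon-\lambda)n}\to0.$$
This is the required contradiction.

*Step 3: conclusion.* By Step 2 and Lemma 3, $\mu$ has a nonzero absolutely continuous part. This part is invariant, since $m(\mathcal C_g)=0$. By ergodicity, $\mu\ll m$.

If $F_1=F_0$, then by (2), $E(\hat x)$ is conditionally independent of every $x_{-n}$ given $x_0$. Being a function of the history, it is then a function of $x_0$, contrary to Step 2. So $F_1<F_0\le\chi_u+\chi_c$. ∎

## 5. Negative centre exponent

This is the familiar argument of [BV], arranged so that critical points play no role.

**Lemma 6.** *An ergodic $\mu\in\mathcal G(g)$ with $\chi_c<0$ is physical. If standard families $\nu_i$ converge to $\nu$ and $\nu(B(\mu))>0$, then $\limsup\nu_i(B(\mu))>0$.*

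*Proof.* Let $\gamma$ be a standard curve that meets $B(\mu)$ in positive length. We claim that all nearby standard curves $\gamma'$, and all small translates $\gamma'$ of $\gamma$, meet $B(\mu)$ in length bounded below.

For small $\varepsilon$, the continuous function $\varphi=\log(\|Dg|E^c\|+\varepsilon)$ has negative integral. Choose a compact set $A\subset\gamma\cap B(\mu)$ of positive length, avoiding the endpoints, on which $\sum_{k<n}\varphi\circ g^k\le Q-\alpha n$ for all $n$, with $\alpha>0$.

By Peano's theorem, there is an arc tangent to $E^c$, of small radius $s$, about each point of $A$. By uniform continuity and induction, its $n$th image has radius at most $se^{Q-\alpha n}\le\delta_0/4$. These arcs cross $\gamma'$.

Let $A'$ be the set of $y\in\gamma'$ such that, for some $x\in A$, we have $d(g^nx,g^ny)\le se^{Q-\alpha n}$ for all $n$. It is a compact subset of $B(\mu)$, and every $x\in A$ has such a partner $y$.

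Take a maximal set $\{x_i\}\subset A$ whose $n$th images are $3\delta_0$-separated along $g^n\gamma$. Then $|A|\le C\sum1/a_n(x_i)$. By (P5), any two of these orbits are $\delta_0$ apart at some time $k\le n$. So the $n$th images of their partners $y_i$ are $c$-separated along $g^n\gamma'$. By (P2), the $Ce^{-\lambda n}$-neighbourhood of $A'$ in $\gamma'$ has length at least $c\sum1/a_n(y_i)\ge c|A|$. Letting $n\to\infty$ proves the claim.

Applied to translates, the claim and Fubini's theorem give $m(B(\mu))>0$. For the last assertion, pass to a subsequence along which the distributions of pairs defining $\nu_i$ converge. Apply the claim to a pair in the support of the limit that gives positive mass to $B(\mu)$. ∎

## 6. Recurrence to the critical set

If too much of an iterated curve lies extremely close to the critical set, then many of its branches must nearly coincide. We show that this forces $F_2\ge\chi_u$ for some $u$-Gibbs measure.

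**Proposition 7.** *Let $f$ be good. There are $\theta>0$, $T_0$ and a $C^2$-neighbourhood $\mathcal U_1$ of $f$ such that*
$$\sigma\{\Delta_g\circ g^T\ge e^{\theta T}\}\le e^{-2\theta T}\tag{5}$$
*for all $g\in\mathcal U_1$, $T\ge T_0$ and standard pairs $\sigma$. Consequently*
$$\mu\{\Delta_g>L\}\le CL^{-2}\qquad(g\in\mathcal U_1,\ \mu\in\mathcal G(g)).\tag{6}$$

*Proof.* Estimate (6) follows from (5) by invariance. We prove (5).

*Step 1: two kinds of critical points.* At a critical point of $f$ we have $\ker Df=E^c$ and $dJ_f\ne0$.

Suppose first that $dJ_f(E^c)\ne0$. On a small *fold disc* about the point, every $g$ near $f$ has the form $(u,w)\mapsto(u,q(u,w))$ in uniformly $C^2$ coordinates. Here $|q_{ww}|\ge c$, and $q_w$ is a nonvanishing multiple of $J_g$.

Let $x=(u,w)$ and $y=(u',w')$ have the same sign of $J_g$, and put $t=d(gx,gy)$. Then $|u-u'|\le Ct$ and $|q(u,w)-q(u,w')|\le Ct$. Also $q_w(u,\cdot)$ has the same sign at $w$ and $w'$, up to an error $Ct$. Hence $c|w-w'|^2\le Ct$, that is,
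$$d(x,y)\le C\,d(gx,gy)^{1/2}.\tag{7}$$

Suppose next that $dJ_f(E^c)=0$. Then, on a small *transverse disc* about the point, $|dJ_g(v)|\ge c|v|$ for all $v$ in the cones and all $g$ near $f$.

Cover the critical points of $f$ that lie under $Y'$ by finitely many discs whose doubles are of these two kinds. Let $V$ be the union of the transverse ones. By (P4), for every standard pair and every $k\ge0$,
$$\sigma\{g^kx\in V,\ |J_g(g^kx)|\le t\}\le Ct.\tag{8}$$
The same holds with the discs slightly enlarged.

*Step 2: a sequence of counterexamples.* Suppose (5) fails. For each $\theta=1/i$ there is then a counterexample $(g,T,\sigma)$, on a curve $\gamma$, with $g$ as close to $f$ and $T$ as large as we wish in terms of $\theta$. We omit the index $i$. All limits below are as $i\to\infty$.

By (H1), there is $s_\theta>0$ such that, for $g$ close enough to $f$ and $T$ large enough,
$$\#\{k<T:|J_g(g^kx)|<s_\theta\}\le\theta T\quad\text{for every }x.\tag{9}$$
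Otherwise a limit of empirical measures would be $f$-invariant and give mass at least $\theta$ to $\mathcal C_f$.

For $x\in\gamma$, let $\zeta_k(x)$ be the image under $g^k$ of the 2-jet $(x,T_x\gamma,0)$. It is within $Ce^{-\lambda k}$ of the almost everywhere defined 2-jet of $g^k\gamma$. Let $k_0=k_0(\theta)$ be large. Call $x$ *exceptional* if, for some $y\in\gamma$ and $k_0\le k\le T$,
$$d(g^kx,g^ky)\le e^{-T^2}\quad\text{but}\quad d(\zeta_k(x),\zeta_k(y))>\theta.$$

By (P6), we can cut $g^k\gamma$ into at most $C_\theta e^{CT}$ arcs on which the 2-jet oscillates by much less than $\theta$. Consider two arcs containing $g^kx$ and $g^ky$ as above. Either they make an angle bounded below in terms of $\theta$, or they are graphs whose difference has second derivative of constant sign, bounded away from zero in terms of $\theta$. In both cases, each meets the $e^{-T^2}$-neighbourhood of the other in length at most $C_\theta e^{-T^2/2}$. So the exceptional set has mass at most $C_\theta e^{CT-T^2/2}$.

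Let $A$ be the set in (5) with the exceptional points removed. Then $\log\sigma(A)=o(T)$, and we may assume $k_0=o(T)$.

Choose $x$ with law $\sigma_A$ and, independently, $k$ uniformly in $\{1,\dots,T\}$. Along a subsequence, the laws of $\zeta_{k-1}(x)$ and $\zeta_k(x)$ have a common limit. By Lemma 1(c), it projects to some $\mu\in\mathcal G(f)$. We shall prove that $\chi_u(\mu)\le F_2(\mu)$, contradicting (H2).

*Step 3: coding deep visits to $V$.* Fix $0<\varepsilon<1/2$, and a large $L_0$ depending on $\varepsilon$. A time $k<T$ is *deep* for $x$ if $g^kx\in V$ and $\Delta_g(g^kx)>L_0$. Attach to it the number $L_k=\lceil\Delta_g(g^kx)\rceil$ and the interval $[k,k+C_0L_k]$, where $C_0\ge\max(n_0,1/\lambda)$ is a fixed integer.

Select disjoint intervals greedily, longest first. Every deep time $k$ then has a selected time $k'$ with
$$L_k\le L_{k'},\qquad|k-k'|\le C_0L_{k'}.\tag{10}$$
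The *list* of $x$ consists of the selected pairs $(k,L_k)$. Its weight is $W=\sum L_k$.

A given list has probability at most $\prod Ce^{-L_k}$. Indeed, if $n\ge k+C_0L_k$, the $n$-arcs have length at most $Ce^{-L_k}$ at time $k$. By (8), those that contain a point with the prescribed visit at time $k$ have total mass at most $Ce^{-L_k}$. Take $n$ to be the next selected time and repeat on the image pairs.

For $L_0$ large,
$$\sum_{\text{lists}}\prod Ce^{-L_k/2}\le\Big(1+C\sum_{L>L_0}e^{-L/2}\Big)^T\le e^{\varepsilon T/4}.$$
Hence $\sigma\{W>\varepsilon T\}\le e^{-\varepsilon T/4}$, and at most $e^{\varepsilon T}$ lists have $W\le\varepsilon T$. Remove $\{W>\varepsilon T\}$ from $A$. Its relative mass tends to zero, so $\mu$ is unchanged.

The *code* of $x$ consists of its list and one square for each selected $k$. This is the square, in a grid of mesh $e^{-C_1L_k}$, that contains the orbit at time $\max(0,k-C_0L_k)$. Take $C_1$ large compared with $C_0\log\sup\|Dg\|$. By (10), two points with the same code satisfy
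$$d(g^kx,g^ky)\le c|J_g(g^kx)|\quad\text{at every deep time $k$ of }x.\tag{11}$$
At most $e^{C\varepsilon T}$ codes occur on $A$, with $C$ independent of $\varepsilon$.

*Step 4: going backwards.* Put $\rho=\exp(-e^{\theta T})$. Let $z(x)$ be the square containing $g^Tx$ in a grid of mesh between $\rho/2$ and $\rho$. Fix a finite partition $\mathcal P$ with $\mu$-null boundaries and diameter less than $ce^{-L_0}$. Put
$$\pi_k(x)=\big(\mathcal P(g^kx),\operatorname{sign}J_g(g^kx)\big),\qquad \eta_k=(\text{code},z,\pi_k,\dots,\pi_{T-1}).$$

Let $x,y\in A$ have the same $\eta_k$, and put $r_j=-\log d(g^jx,g^jy)$. Then $r_T\ge e^{\theta T}-1$. Suppose that $k\le j<T$ and $r_{j+1}\ge T^2$. There are three cases.

- If $\Delta_g(g^jx)\le L_0$, then (P3) gives $r_j\ge r_{j+1}-T$.
- If $j$ is deep, then $\Delta_g(g^jx)\le\varepsilon T$. So (11) and (P3) give the same inequality.
- Otherwise $g^jx$ is in a fold disc, and (7) gives $r_j\ge r_{j+1}/2-T$. If also $|J_g(g^jx)|\ge s_\theta$, the two points are then close enough for (P3), which again gives $r_j\ge r_{j+1}-T$.

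By (9), the halving is needed at most $\theta T$ times. Backward induction gives
$$r_k\ge2^{-\theta T}(e^{\theta T}-1)-T^2\ge T^2.$$
The points of $A$ are not exceptional. So for $k\ge k_0$, the variable $\eta_k$ determines $\zeta_k$ to within $\theta$. Apply Lemma 2(a) to the random jet $\zeta_{k-1}(x)$ and the variable $(k,\eta_k)$. By the chain rule,
$$\limsup\frac1TH(\pi_0,\dots,\pi_{T-1}\mid\text{code},z)=\limsup\frac1T\sum_{k=1}^TH(\pi_{k-1}\mid\eta_k)\le F_2(\mu).\tag{12}$$

*Step 5: the lower bound.* We have $|J_g|\le\rho$ on $g^TA$, and $0$ is a regular value of $J_g$ uniformly in $g$. So $z$ takes at most $C/\rho$ values on $A$.

By (P5), the atom of $(z,\pi_0,\dots,\pi_{T-1})$ through $x$ has $\sigma$-mass at most $C\rho/a_T(x)$. Therefore
$$H(\pi_0,\dots,\pi_{T-1}\mid z)\ge\int\log a_T\,d\sigma_A+\log\sigma(A)-C=T\chi_u(\mu)+o(T).$$
The code has entropy at most $C\varepsilon T$. With (12), this gives $\chi_u(\mu)\le F_2(\mu)+C\varepsilon$. Letting $\varepsilon\to0$ contradicts (H2). ∎

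## 7. The theorem holds near a good map

**Proposition 8.** *Every good map $f$ has a $C^2$-neighbourhood on which conclusions 1–3 hold.*

*Proof. Step 1: (H2) persists.* Otherwise there are $g_i\to f$ and $\mu_i\in\mathcal G(g_i)$ with $F_2(\mu_i)\ge\chi_u(\mu_i)$ and $\mu_i\to\mu\in\mathcal G(f)$. The laws of the unstable jets converge, so $\chi_u(\mu_i)\to\chi_u(\mu)$. By (6), Lemma 2(b) applies, with $\zeta_i$ the 2-jet at time $-1$ and $\eta_i=g_i\zeta_i$. It gives $F_2(\mu)\ge\chi_u(\mu)$, a contradiction.

Fix $g\in\mathcal U_1$ satisfying (H2). By Proposition 5 and Lemma 6, every ergodic element of $\mathcal G(g)$ is physical. So there are at most countably many, and every element of $\mathcal G(g)$ is a countable convex combination of them.

We must exclude two possibilities.

(i) There are infinitely many. In this case let $X_1,X_2,\dots$ be their basins.

(ii) The complement $X$ of all their basins has positive measure. In this case let $X_i=X$ for all $i$.

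In both cases each $X_i$ is forward invariant and has positive measure.

*Step 2: measures carried by $X_i$.* Since $m(gX_i)>0$, the set $X_i$ meets some parallelogram of standard segments in positive measure. By (5) and the Borel–Cantelli lemma, this intersection has a subset $A=A_i$ of positive measure on which $\Delta\circ g^n\le Qe^{\theta n}$ for some $Q$ and all $n$.

Apply (5), for $T_0\le T\le n-n_0$, to the $(n-T)$th image of the parallelogram. Together with the preceding bound, this gives
$$m_A\{\Delta\circ g^n>L\}\le C_AL^{-2}\quad\text{for all }n\text{ and }L.$$
Thus $\Delta^{3/2}$ is uniformly integrable for the averages $n^{-1}\sum_{k<n}g^k_*m_A$. Their limit points lie in $\mathcal G(g)$ by Lemma 1(a). By (6), the upper limit of their integrals of $\Delta^{3/2}$ is bounded independently of $A$.

Choose $x$ with law $m_{A_i}$ and, independently, $k$ uniformly in $\{1,\dots,n_i\}$. Let $\zeta_i$ be the image under $g^{k-1}$ of the 1-jet of the segment at $x$, and let $x_i$ be its base point. Take $n_i\to\infty$ so fast that:

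- $\mathbb E\,\Delta(x_i)^{3/2}$ is bounded;
- $n_i^{-1}\log m(A_i)\to0$;
- the law of $g\zeta_i$ is within $o(1)$, in total variation, of a lifted standard family.

Along a subsequence, the laws of $\zeta_i$ and $g\zeta_i$ have a common limit, which projects to some $\mu\in\mathcal G(g)$.

The basin of any fixed ergodic element of $\mathcal G(g)$ is disjoint from $X_i$ for large $i$. By Lemma 6, no component of $\mu$ has negative centre exponent. Proposition 5 then gives
$$F_1(\mu)<\int\log|J_g|\,d\mu.\tag{13}$$

*Step 3: entropy.* Let $\rho_n$ be the density of $g^n_*m_A$. Given $g^nx$, the conditional probability of $x$ is $\big(m(A)\,|J_{g^n}(x)|\,\rho_n(g^nx)\big)^{-1}$. Also $\int\rho_n\log\rho_n\,dm\ge0$, since $m(M)\le1$. Hence
$$\sum_{k=1}^nH(g^{k-1}x\mid g^kx)=H(x\mid g^nx)\ge\log m(A)+\int\log|J_{g^n}|\,dm_A.$$
Divide by $n=n_i$. Since $H(x_i\mid gx_i)\ge H(x_i\mid gx_i,k)$, uniform integrability gives
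$$\liminf H(x_i\mid gx_i)\ge\int\log|J_g|\,d\mu.\tag{14}$$

Let $\beta_i$ be the expected angle between two conditionally independent copies of the direction of $g\zeta_i$, given $gx_i$. If $\beta_i\to0$, then Lemma 2(b) applies with $l=1$ and $\eta_i=gx_i$, and (14) contradicts (13). So $\beta_i\ge\beta>0$ along a subsequence.

By Lemma 3, the law of $gx_i$ dominates a measure $\rho'_im$ with $\int\rho'_i\,dm\ge c_\beta$ and $\|\rho'_i\|_2\le C_\beta$. This measure is carried by $X_i$.

In case (i), the Cauchy–Schwarz inequality gives $m(X_i)\ge(c_\beta/C_\beta)^2$. This is impossible for infinitely many disjoint sets.

In case (ii), a weak $L^2$ limit $\rho'$ is nonzero, vanishes outside $X$, and satisfies $\rho'm\le\mu$. So $\mu(X)>0$. This is impossible, because each component of $\mu$ is carried by its basin.

This proves conclusion 1, and shows that the physical measures are the ergodic elements of $\mathcal G(g)$. The rest of conclusion 2 follows from (6) and Proposition 5. Conclusion 3 holds because limits of elements of $\mathcal G(g_i)$ lie in $\mathcal G(g)$. ∎

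## 8. Good maps are dense

Fix a finite $r\ge19$. Tsujii [T, §3.2] covers an open dense subset of $\mathcal{PH}^r$ by small $C^r$-bounded open sets $\mathcal V$, each with a cone field as in (P1). We take $\mathcal V\subset\mathcal U$ and use that cone field. His theorem on the "no flat contact condition" [T, §3.6 and Theorem 3.23], applied to images of segments, gives the following.

> For $f$ in an open dense subset of $\mathcal V$, there are $C,\alpha>0$ with this property. For all large $n$, every arc of length at most $1$ in the $n$th image of a segment tangent to the cones meets the $t$-neighbourhood of $\mathcal C_f$ in length at most $Ct^\alpha$, for every $t>0$.

An $n$-arc is within $Ca_n^{-2}$ of a tangent segment, so their $n$th images are within $Ca_n^{-1}$ of each other. Writing $\mu=f^n_*\mu$ and letting $n\to\infty$, we see that every $\mu\in\mathcal G(f)$ gives mass $O(t^\alpha)$ to that neighbourhood. Thus, for these $f$, all $u$-Gibbs measures have finite exponents.

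Condition (H1) is residual, by multijet transversality [GG]. Indeed, the space of $n$-tuples of distinct interior points has dimension $2n$. Requiring that a tuple be an orbit segment with three critical points has codimension $2n+1$. So does requiring that it be a periodic orbit with one critical point. Generically, then, each interior orbit visits $\mathcal C_f$ at most twice, and Poincaré recurrence gives (H1).

By Lemma 1(b), condition (H2) is residual once we prove the following.

**Proposition 9.** *For a residual set of $f\in\mathcal V$, every ergodic measure with finite exponents has $F_2<\chi_u$.*

The device of perturbing many branches independently is taken from [T, §7]. We apply it to curvatures instead of directions.

*Proof.* Put $\varepsilon=\lambda/200$.

*Step 1: countably many closed sets.* For a history, let $A_k$ and $B_k$ be the values of $a_k$ and $b_k$ at the unstable jet at time $-k$. Given $u,\omega,Q$, call the history *regular* if
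$$|\log A_k-uk|\le Q+\varepsilon k,\qquad|\log B_k-\omega k|\le Q+\varepsilon k\qquad(k\ge0).\tag{15}$$
With constants depending on $\omega$ and $Q$, this implies
$$|J(x_{-k})|\asymp B_k/B_{k-1}\ge ce^{-2\varepsilon k}.\tag{16}$$

Suppose $f$ has an ergodic measure with finite exponents and $F_2\ge\chi_u$. Choose rationals $u,\omega$ at distance less than $\varepsilon$ from $\chi_u,\chi_c$, and an integer $q>8(2u-\omega)/\lambda$.

The measure is not periodic, since $F_2>0$. By Birkhoff's theorem and (2), there are an integer $Q$, a 2-jet $j$ over a nonperiodic point, and a set $\Gamma$ of regular histories with the following properties. The set $\Gamma$ has positive conditional measure given $j_2=j$. On $\Gamma$ we have $\hat\mu(x_{-n}\mid j)\le e^{-(u-2\varepsilon)n}$ for all $n$ beyond a common threshold.

For large $p$, at least $q$ distinct values of $x_{-p}$ therefore carry positive mass in $\Gamma$. For $n$ at least some $n_1$, each of them extends within $\Gamma$ to at least $e^{(u-3\varepsilon)n}$ values of $x_{-n}$. No positive iterate sends one of these $q$ points to another or to itself, since their common image is not periodic.

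Choose an integer $N>p$ large, and then a rational $\delta$ small; Step 2 says how large and how small, in terms of $u,\omega,Q,p,q$. Choose rational points $w_1,\dots,w_q$ within $\delta$ of our $q$ points, so that the discs $D_i=B(w_i,3\delta)$ are disjoint. From countable families, choose unit vectors $\mathbf n_i$ and a neighbourhood $\mathcal W\subset\mathcal V$ of $f$ such that, for all $g\in\mathcal W$:

- $g^kD_i\cap D_{i'}=\emptyset$ for all $i,i'$ and $1\le k\le N$;
- $\mathbf n_i$ makes an angle at least $c$ with the cones on $gD_i$.

Let $Z$ be the set of $g\in\mathcal W$ for which some 2-jet $j$ has the following property. For every $i\le q$ and $n\ge n_1$, the regular histories with $j_2=j$ and $d(x_{-p},w_i)\le\delta$ take at least $e^{(u-3\varepsilon)n}$ values at time $-n$.

Then $f\in Z$, and only countably many sets $Z$ arise. Each is closed in $\mathcal W$. Indeed, (15) is a closed condition, and by (P3) and (16), distinct regular backward orbits of a given length from one point stay distinct in a limit.

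It remains to show that $Z$ has empty interior. Let $\psi$ be a smooth function supported in $\{|y|<3\}$ and equal to $|y|^2/2$ on $\{|y|\le2\}$. For $g\in\mathcal W$ put
$$\psi_i(x)=\delta^2\psi\Big(\frac{x-w_i}\delta\Big)\mathbf n_i,\qquad g_t=g+\sum_{i=1}^qt_i\psi_i.$$
Here $t$ ranges over a cube about $0$ so small that $g_t\in\mathcal W$ on twice the cube. We prove that $\{t:g_t\in Z\}$ has measure zero.

*Step 2: variation of curvature.* Let $G(t,x,\vartheta)=(t,g_t(x,\vartheta))$ be the action on parameters and 1-jets. Consider a local inverse branch $\Phi$ of $G^n$ along which (15) holds for $k\le n$, with $Q+1$ in place of $Q$. Put $\kappa_{-n}=0$ and apply (1) along the orbit. Call the resulting curvature at time $0$ the function $K_\Phi(t,x_0,\vartheta_0)$.

A dot denotes differentiation along a vector $(\dot t,\dot x_0,\dot\vartheta_0)$. Put $\tau=\delta|\dot t|+|\dot x_0|+|\dot\vartheta_0|$. Constants in this step are independent of $n$, $N$ and $\delta$. Since $\|\psi_i\|_{C^1}\le C\delta$ and $\|g_t\|_{C^3}\le C$,
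$$\begin{aligned}
\dot x_{-k+1}&=Dg_t\,\dot x_{-k}+O(\tau),\\
\dot\vartheta_{-k+1}&=\pm(b_1/a_1)\,\dot\vartheta_{-k}+O(\tau+|\dot x_{-k}|),\\
\dot\kappa_{-k+1}&=\pm(b_1/a_1^2)\,\dot\kappa_{-k}+O(\tau+|\dot x_{-k}|+|\dot\vartheta_{-k}|)+e_k.
\end{aligned}$$
Here $e_k=a_1^{-3}\sum_i\dot t_i\det(Dg_tv,D^2\psi_i(v,v))$, evaluated at time $-k$. By (P1) and (16), we obtain in turn
$$|\dot x_{-k}|\le C\tau\sum_{j<k}\frac{B_j}{B_k}\le C\tau ke^{-\lambda k}\frac{A_k}{B_k},\tag{17}$$
$$\frac{B_k}{A_k}|\dot\vartheta_{-k}|\le C\tau\Big(1+\sum_{j\le k}je^{-\lambda j}\frac{B_{j-1}}{B_j}\Big)\le C\tau,\tag{18}$$
$$\Big|\dot K_\Phi-\sum_{k\le n}\pm\frac{B_{k-1}}{A_{k-1}^2}e_k\Big|\le C\tau\sum_{k\le n}\frac{B_{k-1}}{B_kA_k}\le C\tau.$$
In particular, $K_\Phi$ is uniformly Lipschitz in $(x_0,\vartheta_0)$.

Suppose that $x_{-p}\in B(w_i,2\delta)$. Then $e_k=0$ for all $k\le N$ other than $p$. Also $e_p$ depends only on $\dot t_i$, and $|e_p|\ge c|\dot t_i|$, because $D^2\psi_i(v,v)=\mathbf n_i$ there. Thus, for some $c_0>0$ independent of $n,N,\delta$,
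$$|\partial_{t_i}K_\Phi|\ge c_0-C(\delta+e^{-\lambda N}),\qquad|\partial_{t_{i'}}K_\Phi|\le C(\delta+e^{-\lambda N})\quad(i'\ne i).\tag{19}$$
The requirement on $N$ and $\delta$ is that $C(\delta+e^{-\lambda N})<c_0/2q$.

*Step 3: continuing and counting branches.* Let $n$ be large. Start the computation (17)–(18) at time $-j$, and use $B_{i-1}/B_i\le Ce^{2\varepsilon n}$ for $i\le n$. Along a regular history this gives
$$\|(DG^{k-j})^{-1}\|\le Ce^{2\varepsilon n}\frac{A_kB_j}{B_kA_j}\le Re^{(u-\omega)(k-j)},\qquad R=e^{7\varepsilon n}.$$
So Lemma 4 applies, with $\beta=u-\omega$. Put
$$w=R^{-7}e^{-(u-\omega)n},\qquad\eta=e^{(\omega-2u+3\varepsilon)n},\qquad\text{so that}\quad\eta/w=e^{(52\varepsilon-u)n}.$$

Divide the parameter cube into cubes $P$ of side $\asymp w$. Cover the bounded set of possible unstable 2-jets by $O(\eta^{-4})$ cells of diameter at most $\eta$. Fix a cube $P$, a cell, and a jet $(x^*,\vartheta^*,\kappa^*)$ in that cell.

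Consider the regular histories of the maps $g_t$, $t\in P$, with 2-jet in the cell and $d(x_{-p},w_i)\le\delta$. By Lemma 4, each gives an inverse branch of $G^n$ on $P\times B((x^*,\vartheta^*),2\eta)$. Let $\mathcal B_i$ be the set of these branches. Their orbits stay within $2R^{-5}$ of the original ones, so by (16), Step 2 applies on the whole domain.

For the original history, (1) gives $|K_\Phi-\kappa(\hat x)|\le CB_n/A_n^2\le C\eta$. At its parameter $t$ we therefore have
$$|K_\Phi(t,x^*,\vartheta^*)-\kappa^*|\le C\eta.\tag{20}$$

To count $\mathcal B_i$, evaluate all its branches at one point. By (P3) and (16), any two of the resulting orbits are at least $ce^{-2\varepsilon n}$ apart at some time. So the Bowen balls of length $n$ and radius $s=e^{-3\varepsilon n}$ about their initial points are disjoint.

On each such ball, $a_k$ and $b_k$ have bounded distortion, by (P2) and (16). The ball therefore contains an arc tangent to $E^c$ of length $cs/\max_{k\le n}(B_n/B_k)$. It also contains the segments of length $cs/A_n$ through the points of this arc, in a fixed direction interior to the cones. Comparing areas, and writing $\omega^+=\max(\omega,0)$, we get
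$$\#\mathcal B_i\le Cs^{-2}A_n\max_{k\le n}(B_n/B_k)\le Ce^{(u+\omega^++9\varepsilon)n},\tag{21}$$
where the middle expression is maximized over the branches.

*Step 4: the measure estimate.* Fix $(\Phi^1,\dots,\Phi^q)\in\prod_i\mathcal B_i$. By (19), the map $t\mapsto(K_{\Phi^i}(t,x^*,\vartheta^*))_i$ multiplies sup-norm distances on $P$ by at least $c_0/2$. So the parameters at which all $q$ branches satisfy (20) have measure at most $C\eta^q$.

If $t\in P$ and $g_t\in Z$, with a jet $j$ in our cell, then at least $e^{q(u-3\varepsilon)n}$ tuples satisfy (20) at $t$. Apply Markov's inequality and (21), and sum over the $O(w^{-q})$ cubes and $O(\eta^{-4})$ cells. This gives
$$\operatorname{Leb}\{t:g_t\in Z\}\le C\eta^{-4}\Big(e^{(\omega^++12\varepsilon)n}\,\frac\eta w\Big)^q\le Ce^{4(2u-\omega)n}\,e^{q(\omega^+-u+64\varepsilon)n}.$$
Here $\omega^+-u+64\varepsilon\le-\lambda+66\varepsilon<-\lambda/2$. By the choice of $q$, the right side tends to $0$ as $n\to\infty$. So $Z$ has empty interior. ∎

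**Proof of the Theorem.** Let $\mathcal O$ be the union of the open neighbourhoods given by Proposition 8, over all choices of $\mathcal U$ and all good maps. It is $C^2$-open, and its elements satisfy conclusions 1–3.

By this section, good maps are dense in $\mathcal{PH}^r$ for every finite $r\ge19$. Since $\mathcal O$ is $C^2$-open and smooth maps are dense in each $\mathcal{PH}^r$, the set $\mathcal O\cap\mathcal{PH}^r$ is dense in $\mathcal{PH}^r$ for every $2\le r\le\infty$. ∎
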